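\documentclass[reqno]{amsart}
\usepackage[left=3.2cm, right=3.2cm, bottom=4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\renewcommand{\d}{\text{\rm d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Sharp gradient bounds over convex bodies]{Sharp gradient bounds for maximal functions over convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{42B25, 46E35, 26B30, 52A23}
\keywords{Maximal operators, bounded variation, convex bodies, high dimensions}

\begin{abstract}
Let $M_K$ be the centered maximal operator associated to an arbitrary convex body $K\subset\R^d$ of eccentricity $\kappa$. We prove that
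$$\Var(M_Kf)\leq C\,d\log(2d\kappa)\,\Var(f)$$
for every function $f$ of bounded variation, with $C$ an absolute constant. No smoothness, curvature or symmetry of $K$ is assumed. For $d\geq2$ and $\kappa\geq 8d^3$ the estimate is optimal in $d$ and $\kappa$ simultaneously. In particular, cubes, $\ell^q$-balls and all bodies in John position admit the constant $O(d\log d)$, a counterpart at the derivative level of the weak type bound of Stein and Str\"omberg. We also obtain the optimal bound for dyadic radii and an endpoint estimate for a single partial derivative.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some background} By a {\it convex body} we mean a bounded open convex set $K\subset\R^d$ containing the origin. Its centered maximal operator is
$$M_Kf(x)=\sup_{r>0}\frac{1}{|rK|}\int_{rK}|f(x+y)|\,\d y,$$
and we write $M_K^{\rm dy}$ when $r$ is restricted to the integer powers of $2$. A classical theme is the dependence of bounds for $M_K$ on the body and on the dimension. Stein and Str\"omberg \cite{SS} proved that the weak type $(1,1)$ constant is $O(d\log d)$ for every symmetric $K$; see \cite{NT} for extensions. We study the same question for the first derivative.

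\smallskip

Kinnunen \cite{Ki} showed that the Hardy-Littlewood maximal operator acts boundedly on $W^{1,p}$ for $p>1$, and Haj\l asz and Onninen \cite{HO} asked for an $L^1$-bound on the gradient. Affirmative answers were first found on the line \cite{Ta, AP, Ku}, for radial data \cite{Lu, CGR} (for the uncentered, heat flow and Poisson operators), and for uncentered cubes \cite{We}. Recently the centered problem was solved for disks in \cite{OA}, and Long \cite{Lo} extended that proof to all dimensions and to bodies with $C^{1,\theta}$ boundary. The constants in \cite{Lo} depend on $d$ and on the regularity of $\partial K$ in an unspecified way, and nonsmooth bodies such as the cube are left open there.

\smallskip

The growth of the constant was taken up by Carneiro and Weigt \cite{CW}. For the Euclidean ball they proved that it is at least of order $\sqrt d\,\log d$, and they obtained an upper bound of this order for radial decreasing functions and for radial characteristic functions.

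\subsection{The dependence on the body and on the dimension} Let $B_r$ be the open Euclidean ball of radius $r$ centered at the origin. The {\it eccentricity} of $K$ is
$$\kappa(K)=\min\{R/r\ :\ B_r\subset K\subset B_R\}.$$
We write $\Var(f)=|Df|(\R^d)$, and $BV(\R^d)$ is the space of $f\in L^1(\R^d)$ with $\Var(f)<\infty$. Our main result is a bound that depends on $K$ only through its eccentricity.

\begin{theorem}\label{Thm1}
Let $d\geq1$ and let $K\subset\R^d$ be a convex body with $\kappa(K)\leq\kappa$. For every $f\in BV(\R^d)$,
$$\Var(M_Kf)\lesssim d\log(2d\kappa)\,\Var(f)\qquad{\rm and}\qquad \Var\big(M^{\rm dy}_Kf\big)\lesssim \log(2d\kappa)\,\Var(f),$$
with absolute implicit constants. If $f\in W^{1,1}(\R^d)$, then both maximal functions are weakly differentiable.
\end{theorem}

Every $\ell^q$-ball, $1\leq q\leq\infty$, has eccentricity at most $\sqrt d$, and every body in John position has eccentricity at most $d$. For all of these we get
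$$\|\nabla M_Kf\|_{L^1(\R^d)}\lesssim d\log (2d)\,\|\nabla f\|_{L^1(\R^d)}.$$
Once $\kappa$ exceeds a fixed power of $d$, neither bound in Theorem \ref{Thm1} can be improved.

\begin{theorem}\label{Thm2}
Let $d\geq2$ and $\kappa\geq8d^3$. With the suprema taken over the convex bodies with $\kappa(K)\leq\kappa$ and over the nonzero $f\in BV(\R^d)$, we have
$$\sup_{K,f}\frac{\Var(M_Kf)}{\Var(f)}\simeq d\log\kappa\qquad{\rm and}\qquad\sup_{K,f}\frac{\Var(M^{\rm dy}_Kf)}{\Var(f)}\simeq\log\kappa.$$
\end{theorem}

We do not claim that Theorem \ref{Thm1} is optimal for $\kappa<8d^3$, nor for any particular body such as the ball or the cube.

\smallskip

The proof grows out of an idea of Carneiro and Gonz\'alez-Riquelme \cite{CGR}. They cut a radial maximal function into monotone pieces and integrate by parts on each piece. After that, only the {\it size} of the maximal function matters, and this is trapped between known functions. In their setting the monotone pieces come from subharmonicity \cite{CS}. Here we cut the range of radii at random, in such a way that on each piece the gradient of the maximal function lies in a fixed cone, up to a summable error. We then integrate by parts along the axis of the cone and use a trapping estimate.

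\smallskip

Several ingredients have precedents. Following a random direction through the scales, charging each error according to its size, and concentrating mass in thin shells by means of nested bodies through an anchor point all appear in \cite{OA, Lo}, and \cite{Lo} uses identities akin to \eqref{identity}. The stopping time is of corona type \cite{Ga}, and grouping radii in blocks of polynomial ratio goes back to \cite{SS, NT}. There are two main new points. First, the blocks are assembled with no loss in $d$ or $\kappa$ (\S\ref{smooth}). Second, a single block is treated with no regularity of $\partial K$ (Lemmas \ref{heavy} and \ref{exceptional}). There we must deal with a large mass lying just outside a flat face, which nested bodies do not detect.

\subsection{A single partial derivative} Since the eccentricity enters only through a logarithm, a linear change of variables gives a bound for one derivative at a time. For a unit vector $\theta$ let $\Var_\theta(f)=|\theta\cdot Df|(\R^d)$.

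\begin{theorem}\label{Thm3}
If $\kappa(K)\leq\kappa$ and $f\in BV(\R^d)$ is nonzero, then
$$\Var_\theta(M_Kf)\lesssim d\,\Var_\theta(f)\,\log\left(2d\kappa\,\frac{\Var(f)}{\Var_\theta(f)}\right).$$
\end{theorem}

The dependence on the quotient cannot be removed when $d\geq2$; see the remark at the end of the paper.

\subsection{Notation} We write $X\lesssim Y$ if $X\leq CY$ with an {\it absolute} constant $C$, and $X\simeq Y$ if the reverse bound holds too. The letter $C$ denotes absolute constants that may vary. The indicator of a set $H$ is $\chi_H$, and $t_+=\max\{t,0\}$. The {\it direction} of a vector $p$ is $p/|p|$, or some fixed unit vector if $p=0$.

\section{Proof of Theorem \ref{Thm1}}

\subsection{Preliminaries} By scaling we may assume that $B_{1/\kappa}\subset K\subset B_1$. Let $A$ be the power of $2$ with $2^{40}d\kappa\leq A<2^{41}d\kappa$, and let $L_j=A^j$ for $j\in\Z$. We treat both operators together, setting
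$$\mathcal R=(0,\infty),\quad\Lambda=d\log A,\qquad{\rm or}\qquad\mathcal R=2^{\Z},\quad\Lambda=\log A.$$
Until \S\ref{general}, the function $f\in C_c^\infty(\R^d)$ is real-valued and {\it may change sign}. Define
$$u(x,r)=\frac1{|rK|}\int_{rK}f(x+y)\,\d y,\qquad v_k=\max_{r\in\mathcal R\cap[L_{k-3},L_{k-2}]}u(\cdot,r),\qquad v_{k,l}=\max_{k\leq i\leq l}v_i.$$
The functions $v_k$ and $v_{k,l}$ are Lipschitz with compact support. Recall that the gradient of a maximum of finitely many Lipschitz functions agrees, at almost every point, with the gradient of one of them.

\smallskip

Let $\xi_j=\chi_{B_{L_j}}/|B_{L_j}|$, and put
$$\varphi_k=\xi_k*\xi_{k-1}*\xi_{k-2}*\cdots,\qquad \varphi_{k,j}=\xi_k*\cdots*\xi_{j+1}\ \ (j<k),\qquad g_k=\varphi_k*\nabla f.$$
Then $g_k=\varphi_{k,j}*g_j$, so $a_k:=\|g_k\|_1$ is non-increasing in $k$ and at most $\|\nabla f\|_1$. For a unit vector $e$ and $p\in\R^d$ let
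$$\Phi_e(p)=|p|-e\cdot p,\qquad\Psi_e(p)=(|p|-2\,e\cdot p)_+.$$
Both are nonnegative and sublinear, and $\Psi_e\leq2\Phi_e$. The function $\Psi_e$ is $3$-Lipschitz and vanishes on a cone around $e$. Since $2\Phi_e(p)=|p|\,\big|\frac p{|p|}-e\big|^2$, any two unit vectors $e,n$ satisfy
\begin{equation}\label{triangle}
|p|\,|e-n|^2\leq4\Phi_e(p)+4\Phi_n(p).
\end{equation}
The next result says that $v_k$ is nearly monotone wherever the smoothed gradients $g_j$ point in one direction. It is proved in Section \ref{Sec3}.

\begin{proposition}\label{block}
For every $k\in\Z$, every unit vector $e$ and every ball $U\subset\R^d$,
$$\int_U\Psi_e(\nabla v_k)\lesssim\Lambda\sum_{j<k}2^{j-k}\int_{U+B_{L_{k-1}}}\Phi_e(g_j).$$
\end{proposition}

\subsection{Smooth case}\label{smooth} Fix $k_0\leq k_1$. We claim that
\begin{equation}\label{goal}
\|\nabla v_{k_0,k_1}\|_1\lesssim\Lambda\,\|\nabla f\|_1.
\end{equation}

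\subsubsection*{Step 1: Mass and excess} Let $\Theta_k^+$ and $\Theta_k^-$ be the indicators of $B_{L_k+3L_{k-1}}$ and $B_{L_k-4L_{k-1}}$, respectively, divided by $|B_{L_k}|$. Since $A\geq2^{40}d$, their integrals differ from $1$ by less than $1/200$. Looking at the supports we find, for $j<k$,
\begin{equation}\label{kernels}
\begin{gathered}
\Theta_k^-\leq\varphi_{k,j}\leq\Theta_k^+,\qquad\Theta_{k+1}^-*\Theta_k^+\leq2\varphi_{k+1,j},\\
\xi_{k+1}*\Theta_k^+\leq2\Theta^+_{k+1},\qquad\xi_{k+1}*(\Theta_k^+-\Theta_k^-)\leq\tfrac1{100}\Theta_{k+1}^+.
\end{gathered}
\end{equation}
Define the {\it mass}, the {\it edge mass} and the {\it excess} in the direction $e$ by
\begin{gather*}
m_k=\sum_{j<k}2^{j-k}\,\Theta_k^+*|g_j|,\qquad m_k^\circ=\sum_{j<k}2^{j-k}(\Theta_k^+-\Theta_k^-)*|g_j|,\\
\varepsilon_k(\cdot,e)=\sum_{j<k}2^{j-k}\,\Theta_k^+*\Phi_e(g_j).
\end{gather*}
Let $n_k(y)$ be the direction of $\sum_{j<k}2^{j-k}\Theta_k^+*g_j(y)$. It minimizes $e\mapsto\varepsilon_k(y,e)$, and we call the minimum $\varepsilon_k(y)$. The kernel $\varphi_k$ is at most $|B_{L_k}|^{-1}$ and is supported in $B_{L_k+2L_{k-1}}$. Hence Proposition \ref{block} gives
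\begin{equation}\label{block2}
\varphi_k*\Psi_e(\nabla v_k)\lesssim\Lambda\,\varepsilon_k(\cdot,e)\qquad{\rm and}\qquad\varphi_k*|\nabla v_k|\lesssim\Lambda\,m_k,
\end{equation}
where the second bound follows from the first because $|p|\leq\Psi_e(p)+\Psi_{-e}(p)$.

\smallskip

If $e$ is the direction of $g_{k+1}(y)$, then \eqref{kernels} yields
$$\Theta^-_{k+1}*\varepsilon_k(y)\leq2\sum_{j<k}2^{j-k}\varphi_{k+1,j}*\Phi_e(g_j)(y)=2\sum_{j<k}2^{j-k}\big(\varphi_{k+1,j}*|g_j|(y)-|g_{k+1}(y)|\big).$$
Therefore $\|\varepsilon_k\|_1\lesssim\sum_{i\geq1}2^{-i}(a_{k-i}-a_{k+1})$. Summing in $k$ and telescoping,
\begin{equation}\label{excess}
\sum_k\|\varepsilon_k\|_1\lesssim\|\nabla f\|_1.
\end{equation}

\subsubsection*{Step 2: Choice of the directions} Let $X$ be distributed according to Lebesgue measure on $\R^d$, and let $Z_j$ be random vectors with densities $\xi_j$, independent of each other and of $X$. We write $\E$ for the integral with respect to the resulting $\sigma$-finite product measure. Put $Y_k=X+\sum_{j\leq k}Z_j$, and let $\mathcal F_k$ be the $\sigma$-algebra generated by $(Y_l)_{l\geq k}$. By translation invariance, $(Y_k,(Z_j)_j)$ has the same distribution as $(X,(Z_j)_j)$. Thus, given $\mathcal F_k$, the point $X$ has density $\varphi_k(Y_k-\cdot)$ and the point $Y_{k-1}$ has density $\xi_k(Y_k-\cdot)$.

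\smallskip

In Steps 2, 3 and 5, the functions $g_k$, $m_k$, $m_k^\circ$, $\varepsilon_k$ and $n_k$ are evaluated at $Y_k$ unless they occur in a convolution or a norm. For instance $\E[g_k\,|\,\mathcal F_{k+1}]=g_{k+1}$, and $|g_k|\leq m_k$ by \eqref{kernels}.

\smallskip

Let $c=1/2000$. We define $\mathcal F_k$-measurable unit vectors $e_k$ for $k=k_1,k_1-1,\ldots,k_0$. We say that there is a {\it switch} at $k$ if $k=k_1$, or if $k<k_1$ and $\Phi_{e_{k+1}}(g_k)>c\,m_k$. At a switch $e_k$ is the direction of $g_k$; otherwise $e_k=e_{k+1}$. Let $s_k$ be the indicator of a switch at $k$. For $k<k_1$,
$$\E\,\Phi_{e_k}(g_k)+\E\big[s_k\Phi_{e_{k+1}}(g_k)\big]=\E\,\Phi_{e_{k+1}}(g_k)=\E\,\Phi_{e_{k+1}}(g_{k+1})+a_k-a_{k+1}.$$
Summing these identities and using $\E\,m_{k_1}\leq2\|\nabla f\|_1$, we get
\begin{equation}\label{switch}
\sum_{k=k_0}^{k_1}\E[s_km_k]\lesssim\|\nabla f\|_1.
\end{equation}

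\subsubsection*{Step 3: The chosen direction is usually a good one} Let $\alpha_k=(|e_k-n_k|-\frac18)_+$. We show that
\begin{equation}\label{aligned}
\sum_{k=k_0}^{k_1}\E\big[m_k\alpha_k^2\big]\lesssim\|\nabla f\|_1.
\end{equation}
By \eqref{excess} and \eqref{switch}, the events $\{\varepsilon_k>c\,m_k\}$ and $\{s_k=1\}$ give an acceptable contribution. Suppose that neither occurs.

\smallskip

First let $m_k^\circ\leq m_k/2$. Then $m':=\sum_{j<k}2^{j-k}\varphi_{k,j}*|g_j|(Y_k)\geq m_k/2$. Moreover $m'-n_k\cdot g_k\leq\varepsilon_k$, and so
$$m'-e_k\cdot g_k=(m'-|g_k|)+\Phi_{e_k}(g_k)\leq\varepsilon_k+c\,m_k.$$
Averaging \eqref{triangle} gives $m'|e_k-n_k|^2\leq12c\,m_k$. Since $24c<1/64$, we have $m_k\alpha_k^2=0$.

\smallskip

Now let $m_k^\circ>m_k/2$. As $e_k=e_{k+1}$,
$$m_k\alpha_k^2\leq4m_k^\circ\,\alpha_{k+1}^2+2m_k|n_k-n_{k+1}|^2\leq4m_k^\circ\,\alpha_{k+1}^2+8\varepsilon_k+8\varepsilon_k(Y_k,n_{k+1}),$$
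again by \eqref{triangle}. From \eqref{kernels} we have $\E[m_k^\circ\,|\,\mathcal F_{k+1}]\leq m_{k+1}/50$ and $\E[\varepsilon_k(Y_k,n_{k+1})\,|\,\mathcal F_{k+1}]\leq4\varepsilon_{k+1}$. This case therefore contributes at most
$$\tfrac{4}{50}\,\E\big[m_{k+1}\alpha_{k+1}^2\big]+8\|\varepsilon_k\|_1+32\|\varepsilon_{k+1}\|_1.$$
We sum over $k<k_1$ and absorb the first term to obtain \eqref{aligned}.

\smallskip

If $|e_k-n_k|\leq\frac14$, then $(|p|-4e_k\cdot p)_+\leq2\Psi_{n_k}(p)$ for all $p$. Otherwise $\alpha_k>\frac18$, and we use $(|p|-4e_k\cdot p)_+\leq5|p|$. Conditioning on $\mathcal F_k$ and applying \eqref{block2}, \eqref{excess} and \eqref{aligned}, we conclude that
\begin{equation}\label{cone}
\sum_{k=k_0}^{k_1}\E\big(|\nabla v_k(X)|-4\,e_k\cdot\nabla v_k(X)\big)_+\lesssim\Lambda\,\|\nabla f\|_1.
\end{equation}

\subsubsection*{Step 4: The trapping estimate} Let $O_k=\sup_{0<r\leq L_{k-2}}|u(\cdot,r)-f|$. We claim that every Lipschitz function $H$ with $|H|\leq2O_k$ satisfies
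\begin{equation}\label{trap}
|\varphi_k*\nabla H|\lesssim m_k\quad{\rm on}\ \R^d.
\end{equation}
We have $|\nabla\varphi_k|\leq\|\xi_k\|_\infty\Var(\xi_{k-1})=d\,L_{k-1}^{-1}|B_{L_k}|^{-1}$. Since $d\leq A$, after an integration by parts it suffices to show that, for each ball $U$ and $U^+=U+B_{L_{k-1}}$,
\begin{equation}\label{trap2}
\int_UO_k\lesssim L_{k-2}\sum_{j<k}2^{j-k}\int_{U^+}|g_j|.
\end{equation}
Let $f_j=\varphi_j*f$ and fix $i\leq k$. For radii in $[L_{i-3},L_{i-2}]$ we decompose
$$f=f_{i-4}+\sum_{j<i-4}(f_j-\xi_{j+1}*f_j).$$
For the first term we integrate the derivative of the average with respect to $r$. For the other terms we use that $\sup_{L_{i-3}\leq r\leq L_{i-2}}\chi_{rK}/|rK|$ has integral $1+d\log A\leq A^2-1$, and that $\int_V|f_j-\xi_{j+1}*f_j|\leq L_{j+1}\int_{V+B_{L_{j+1}}}|g_j|$ for each ball $V$. This gives
$$\int_U\,\sup_{L_{i-3}\leq r\leq L_{i-2}}|u(\cdot,r)-f|\leq L_{i-2}\int_{U^+}|g_{i-4}|+\sum_{j<i-4}L_{j+3}\int_{U^+}|g_j|.$$
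After summing over $i\leq k$, the coefficient of $\int_{U^+}|g_j|$ is at most $(k-j)\min\{L_{j+3},L_{k-2}\}\lesssim2^{j-k}L_{k-2}$. This proves \eqref{trap2}.

\subsubsection*{Step 5: Integration by parts on the monotone pieces} The switches divide $\{k_0,\ldots,k_1\}$ into random pieces $\{k+1,\ldots,l\}$. Here $l$ is a switch, and $k$ is the next switch below $l$, or $k=k_0-1$ if there is none. On such a piece $e_i=e_l$. Hence, almost everywhere,
$$|\nabla v_{k_0,k_1}(X)|\leq4\sum_{\rm pieces}e_l\cdot\nabla v_{k+1,l}(X)+\sum_{i=k_0}^{k_1}\big(|\nabla v_i(X)|-4\,e_i\cdot\nabla v_i(X)\big)_+.$$
The last sum is controlled by \eqref{cone}. In the first sum we write
$$v_{k+1,l}=f+(v_{k_0,l}-f)-(v_{k_0,l}-v_{k+1,l}).$$
For the first two terms we condition on $\mathcal F_l$. Since $|g_l|\leq m_l$ and $|v_{k_0,l}-f|\leq O_l$, their total contribution is $\lesssim\sum_l\E[s_lm_l]$ by \eqref{trap}.

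\smallskip

The third term vanishes if $k=k_0-1$. Otherwise it lies between $0$ and $2O_k$, because $v_{k+1,l}\geq u(\cdot,L_{k-2})$. The event that $\{k+1,\ldots,l\}$ is a piece belongs to $\mathcal F_k$, and for fixed $k$ these events are disjoint subsets of $\{s_k=1\}$. Conditioning on $\mathcal F_k$ and using \eqref{trap}, we bound this contribution by $C\sum_k\E[s_km_k]$. Now \eqref{switch} gives \eqref{goal}.

\subsection{General case}\label{general} Let $f\in BV(\R^d)$ be real-valued, and take $f_n\in C_c^\infty(\R^d)$ with $f_n\to f$ in $L^1$ and $\|\nabla f_n\|_1\to\Var(f)$. The corresponding functions $v_{k_0,k_1}$ converge uniformly, so by lower semicontinuity \eqref{goal} holds for $f$, with $\Var(f)$ on the right. We apply this to $|f|$, recalling that $\Var(|f|)\leq\Var(f)$. As $k_0\to-\infty$ and $k_1\to\infty$, the functions $v_{k_0,k_1}$ increase to the maximal function $v$. It is locally integrable, since $f\in L^{d/(d-1)}$ (that is, $L^\infty$ if $d=1$). Lower semicontinuity gives $\Var(v)\lesssim\Lambda\Var(f)$.

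\smallskip

For $f\in W^{1,1}(\R^d)$ we localize, as in \cite{Lo}. We may assume that $f\geq0$. Let $t=L_{m-2}$, and let $Q$ be a cube of side $t$. Apply \eqref{goal}, with $k_1=m$, to $\zeta\,(f-f_{5Q})$, where $f_{5Q}$ is the mean of $f$ on $5Q$ and $\zeta$ is a cutoff that equals $1$ on $3Q$ and is supported in $5Q$. Poincar\'e's inequality gives $\int_Q|\nabla v_{k_0,m}|\leq C_{d,\kappa}\int_{5Q}|\nabla f|$. The functions $v_{m+1,k_1}$ are Lipschitz, uniformly in $k_1$. Summing over a grid of cubes and passing to the limit, we get for each open set $\Omega$
$$|Dv|(\Omega)\leq C_{d,\kappa}\int_{\Omega+B_{5\sqrt d\,t}}|\nabla f|+C_{d,\kappa,t,f}\,|\Omega|.$$
Let $\Omega$ shrink to a compact null set, and then let $t\to0$. This shows that $Dv$ is absolutely continuous. Theorem \ref{Thm1} is thus reduced to Proposition \ref{block}.

\section{Proof of Proposition \ref{block}}\label{Sec3}

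\subsection{Preliminaries} The set $\mathcal R\cap[L_{k-3},L_{k-2}]$ is a union of $\lesssim\Lambda$ intervals $[a,ab]$ with $1\leq b\leq1+1/d$; in the dyadic case $b=1$. It suffices to prove the estimate for one such interval, without the factor $\Lambda$. We dilate so that $a=1$, keeping the names $L_j$ for the rescaled lengths, and we normalize Lebesgue measure so that $|K|=1$. Put
$$v=\max_{1\leq r\leq b}u(\cdot,r),\qquad\Phi=\Phi_e,\qquad\Psi=\Psi_e,\qquad b_j=\Phi(g_j)\,\chi_{U+B_5}.$$
Let $J=k-n_0$, where $n_0$ is a large absolute constant. Our goal is
\begin{equation}\label{goal2}
\int_U\Psi(\nabla v)\lesssim\sum_{j\leq J}2^{j-J}\int b_j.
\end{equation}
For $j\leq J$ set $\gamma_j=A^{(j-k+3)/20}$ and $\eta_j=\gamma_j^{15}$. Then
$$L_j\leq\gamma_j^{20},\qquad\gamma_{j-1}\leq\gamma_j/4,\qquad J-j+1\leq1/\gamma_j.$$
In this section we write $X\lessapprox Y$ if $X\leq A^CY$, where $C$ is absolute and {\it does not depend on $n_0$}. We choose $n_0$ so large that $A^C\gamma_J$ is small for each of the finitely many exponents $C$ that occur.

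\smallskip

Let $N(y)=\inf\{r>0:y\in rK\}$ be the gauge of $K$. It is convex and $\kappa$-Lipschitz, and $N(y)\geq|y|$. Let $q(y)$ be a Borel choice of subgradient of $N$ at $y$. Then $q$ is continuous and equal to $\nabla N$ almost everywhere, and
$$q(y)\cdot y=N(y),\qquad q(y)\cdot y'\leq N(y')\ \ \text{for all }y',\qquad1\leq|q(y)|\leq\kappa\ \ (y\neq0).$$
The weight $W=\exp(-2d(N-1)_+)$ satisfies $\int W\leq2$, and $W\gtrsim1$ on $(1+2/d)K$. Define
$$\beta_j(x)=\int W(y)\,b_j(x+y)\,\d y,\qquad\beta=\sum_{j\leq J}\gamma_j\beta_j,\qquad t_j=\gamma_j^{-2}\beta,\qquad T_j=\gamma_j^{-5}\beta.$$
Both $W$ and $\beta$ change by a bounded factor over distances at most $1/A$.

\subsubsection{Replacing the gradient by a positive function} Let $\mathcal T$ be the space of bounded, compactly supported real Borel functions that are continuous almost everywhere. Let $\osc_ih(z)$ be the oscillation of $h$ on $z+B_{3L_{i+1}}$, and put
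$$p_j'(h)=\sum_{i<j}\int\osc_ih\ \Phi(g_i),\qquad p_j(h)=\int|h|\,\Phi(g_j)+p_j'(h).$$

\begin{lemma}\label{positive}
For each $j$ there is an integrable function $\nu_j\geq0$ such that, for all $h\in\mathcal T$,
\begin{equation}\label{upper}
\left|\int h\,\nabla f\right|\lesssim\int|h|\,\nu_j+p_j'(h),
\end{equation}
and, if $h\geq0$,
\begin{equation}\label{lower}
\Phi\left(\int h\,\nabla f\right)\leq p_j(h),\qquad e\cdot\int h\,\nabla f\geq\int h\,\nu_j-2p_j(h).
\end{equation}
\end{lemma}

\begin{proof}
Let $h\geq0$, and let $h_i(z)$ be the infimum of $h$ on the open ball with center $z$ and radius $\sum_{l\leq i}L_l$. Then $\rho_i:=h_i-\xi_{i+1}*h_{i+1}$ satisfies $0\leq\rho_i\leq\osc_ih$. Also $\varphi_i*h_i\to h$ at the points of continuity, as $i\to-\infty$. Hence $h=\varphi_j*h_j+\sum_{i<j}\varphi_i*\rho_i$ almost everywhere, and
$$\int h\,\nabla f=\int h_jg_j+\sum_{i<j}\int\rho_ig_i.$$
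The first inequality in \eqref{lower} follows from the sublinearity of $\Phi$.

\smallskip

Let $\sigma=e\cdot\nabla f$, and consider on $\mathcal T$ the finite seminorm
$$\tilde p(h)=\inf_{h'\in\mathcal T}\Big(p_j(h')+\int|h-h'|\,|\sigma|\Big).$$
By what we just proved, $\int h'_+\sigma\geq-p_j(h'_+)\geq-p_j(h')$. If $h\geq0$, then $|h-h'_+|\leq|h-h'|$, and so $\int h\sigma\geq-\tilde p(h)$. It follows that
$$h\mapsto\inf\Big\{\tilde p(h+h')+\int h'\sigma\ :\ 0\leq h'\in\mathcal T\Big\}$$
is a sublinear functional lying between $-\tilde p$ and $\tilde p$. By the Hahn-Banach theorem it dominates a linear functional $\ell$. Then $|\ell(h)|\leq\tilde p(h)\leq\int|h||\sigma|$, so $\ell(h)=\int h\sigma'$ for a function with $|\sigma'|\leq|\sigma|$. For $h\geq0$ we have $\ell(-h)\leq\int h\sigma$, and hence $\sigma+\sigma'\geq0$.

\smallskip

Take $\nu_j=\sigma+\sigma'+\Phi(g_j)$. Since $|\int h\sigma'|\leq p_j(h)$, the second inequality in \eqref{lower} holds. For \eqref{upper}, apply the identity $|p|=e\cdot p+\Phi(p)$ to $p=\int h_\pm\nabla f$.
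\end{proof}

From now on the test functions are written in the variable $y=z-x$, for a base point $x$ within distance $1/A$ of $U$, and they vanish where $N(y)>b$. We abbreviate
$$P(h)=\int h(y)\,\nabla f(x+y)\,\d y,\qquad D(h)=\int h(y)\,y\cdot\nabla f(x+y)\,\d y,\qquad F_j(s)=\int_{sK}\nu_j(x+y)\,\d y,$$
and we omit the translation by $x$ in other integrals as well. For these test functions, $\Phi(g_i)$ may be replaced by $b_i$ in $p_j$ and $p_j'$. If $\beta$ vanishes somewhere, then all the $b_j$ vanish and \eqref{lower} gives $\Psi(\nabla v)=0$ almost everywhere on $U$. So we assume that $\beta>0$. Since $L_{i+1}/\eta_j\leq A\gamma_i^5$ for $i\leq j$, we have
\begin{equation}\label{lipschitz}
|h|\lessapprox1,\ \ {\rm Lip}(h)\lessapprox\frac1{\eta_j}\quad\Longrightarrow\quad\int\osc_ih\ b_i\lessapprox\gamma_i\beta_i\ \ (i\leq j)\quad{\rm and}\quad p_j(h)\lessapprox t_j.
\end{equation}

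\subsubsection{Two kernels} Let $r\in[1,b]$ be an {\it optimal radius} at $x$, meaning that $v(x)=u(x,r)$, and consider the shell
$$S_j=\{y:|N(y)-r|\leq2\eta_j\}.$$
Suppose that $\dist(r,\{1,b\})\geq\gamma_j$. Let $\omega_j^-$ and $\omega_j^+$ be the averages of $\chi_{sK}$, with respect to $s^{-d-1}\d s$, over $[r-\eta_j,r]$ and $[r,r+\eta_j]$ respectively. They are non-increasing functions of $N$, and they satisfy the hypotheses of \eqref{lipschitz}. Also $\omega_j^-\leq\omega_{j-1}^-\leq\chi_{rK}\leq\omega_j^+$. Since $D(\chi_{sK})=s^{d+1}\partial_su(x,s)$, the optimality of $r$ gives
\begin{equation}\label{signs}
D(\omega_j^+)\leq0\leq D(\omega_j^-).
\end{equation}

\subsection{Large mass outside an optimal body} Call $(x,r)$ a {\it $j$-heavy pair} if $x\in U$, the radius $r$ is optimal at $x$, and
$$\dist(r,\{1,b\})\geq\gamma_j,\qquad\int\omega_j^-\nu_j\leq t_j(x),\qquad F_j(r+2\eta_j)>T_j(x).$$
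Let $\mathcal W$ consist of $e$ and the vectors $e\pm\sqrt d\,e'$, where $e'$ runs through an orthonormal basis of $e^\perp$. The component of $p$ in $e^\perp$ has length at most $(2|p|\Phi(p))^{1/2}$. Therefore
\begin{equation}\label{wp}
w\cdot p\geq\tfrac12\,e\cdot p-\big(d+\tfrac12\big)\Phi(p)\geq-2d\,\Phi(p)\qquad(w\in\mathcal W).
\end{equation}
The radius of a heavy pair is almost monotone along these directions.

\begin{lemma}\label{heavy}
Let $\delta=\gamma_j^2$. Let $(x,r)$ and $(x',r')$ be $j$-heavy pairs with $x'=x-\lambda w$, where $w\in\mathcal W$, $\lambda\geq\delta$ and $|x-x'|\leq1/A$. Then $r'\leq r+(A+1)\delta$.
\end{lemma}

\begin{proof}
Write $t=t_j(x)\simeq t_j(x')$, $s_0=1-\frac1{2d}$ and $s_1=r+A\delta$. Let
$$\tilde u(\cdot,s)=\frac1\delta\int_s^{s+\delta}u(\cdot,s')\,\d s'.$$
For $s\in\{s_0,s_1\}$ we have $\nabla\tilde u(\cdot,s)=P(h)$ with a kernel $h\geq0$ that is $\simeq1$ on $sK$, vanishes outside $(s+\delta)K$, and satisfies the hypotheses of \eqref{lipschitz}.

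\smallskip

By \eqref{lower}, $\Phi(\nabla\tilde u(\cdot,s_1))\lessapprox t$ on the segment from $x$ to $x'$. If $0\leq\lambda'\leq\delta$, then $x-\lambda'w+s_1K$ contains $x+(r+2\eta_j)K$, and \eqref{lower} also gives $e\cdot\nabla\tilde u(x-\lambda'w,s_1)\gtrsim T_j(x)$. We integrate \eqref{wp} along the segment. Since $\delta\,T_j(x)=t/\gamma_j$, this yields
\begin{equation}\label{drop}
\tilde u(x,s_1)-\tilde u(x',s_1)\gtrsim t/\gamma_j.
\end{equation}

For $s_0\leq s\leq r$ we have $u(x,r)-u(x,s)=D(h)$, where $h=\int_s^r\chi_{s'K}\,s'^{-d-1}\d s'$ satisfies $0\leq h\lesssim\omega_j^-$ and ${\rm Lip}(h)\lesssim\kappa$. By \eqref{upper} and \eqref{lipschitz},
$$|v(x)-u(x,s)|\lessapprox t\quad(s_0\leq s\leq r),\qquad\text{and likewise}\qquad|v(x')-u(x',s)|\lessapprox t\quad(s_0\leq s\leq r').$$
The translates of $(s_0+\delta)K$ by the points of the segment lie in $x+(r-\eta_j)K$. Thus \eqref{upper} also gives $|\tilde u(x,s_0)-\tilde u(x',s_0)|\lessapprox t$, and hence $|v(x)-v(x')|\lessapprox t$. If $r'>s_1+\delta$, it follows that $|\tilde u(x',s_1)-v(x)|\lessapprox t$. But $\tilde u(x,s_1)\leq v(x)$, because $s_1+\delta\leq b$. This contradicts \eqref{drop}.
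\end{proof}

\subsection{Concentration of the normals} The next lemma is the geometric core of the proof. If the shell contains a single non-exceptional point, then the innermost mass in the shell sits where the normal to the body is almost the same as at that point.

\begin{lemma}\label{exceptional}
For each $j<J$ there is a measurable set $\mathcal E_j\subset\R^d\times\R^d$ such that
\begin{equation}\label{small}
\sup_z\int\chi_{\mathcal E_j}(x,z)\,W(z-x)\,\d x\lessapprox\gamma_j
\end{equation}
and the following holds. Let $r$ be an optimal radius at $x\in U$, let $y_0\in S_j$ satisfy $(x,x+y_0)\notin\mathcal E_j$, and put $c=q(y_0)$. Then:
\begin{itemize}
\item[(i)] $\dist(r,\{1,b\})\geq\gamma_j$.
\item[(ii)] If $j\leq l\leq J$ and $F_l(s)\leq T_j(x)$, then $\int_{S_j\cap sK}|q-c|\,\nu_l\lessapprox\gamma_j\,\beta(x)$.
\item[(iii)] If $(x,r)$ is $j$-heavy, then $\Psi(-c)=0$.
\end{itemize}
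Moreover, $\int W\osc_jq\lessapprox\gamma_j$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_j$ and $\eta=\eta_j$. Only pairs with $\frac12\leq N(z-x)\leq3$ matter. Among these, $\mathcal E_j$ will be the union of four sets, each satisfying \eqref{small}. All four are Borel sets or projections of Borel sets, so they and their sections are Lebesgue measurable.

\smallskip

\noindent{\it Step 1}. We remove the pairs with $\dist(N(z-x),\{1,b\})\leq2\gamma$. Their weight in \eqref{small} is $\lesssim d\gamma$, and (i) follows.

\smallskip

\noindent{\it Step 2}. Let $\tau_1,\ldots,\tau_d$ be the coordinate vectors multiplied by $\gamma^7$, and let
$$\Delta(y)=\sum_{i}\big(N(y+\tau_i)+N(y-\tau_i)-2N(y)\big)\geq0.$$
A summation by parts gives
$$\int\Delta\,W=-\sum_i\int\big(N(y+\tau_i)-N(y)\big)\big(W(y+\tau_i)-W(y)\big)\,\d y\lessapprox\gamma^{14}.$$
We may therefore remove the pairs with $\Delta(z-x)>\gamma^{13}$. For any $y$ and $y'$ we have
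$$\pm\,q(y')\cdot\tau_i\leq N(y\pm\tau_i)-q(y')\cdot y\qquad{\rm and}\qquad\mp q(y)\cdot\tau_i\leq N(y\mp\tau_i)-N(y).$$
Adding these and summing over $i$,
\begin{equation}\label{gap}
|q(y')-q(y)|\leq\gamma^{-7}\big(\Delta(y)+d\,(N(y)-q(y')\cdot y)\big).
\end{equation}
Since $N(y)-q(y')\cdot y\leq2\kappa|y-y'|$, this also proves the last assertion of the lemma.

\smallskip

\noindent{\it Step 3}. Fix $z$, a vector $\theta$ with $N(\theta)=1$, an index $l\in[j,J]$ and a number $T\in2^\Z$. Let $\psi(s)=\min\{10\eta,(5\eta-s)_+\}$, and for $\rho>0$ define
$$\Gamma(\rho)=\sup\left\{\int_G\psi\big(N(z'-z+\rho\theta)-\rho\big)\,\nu_l(z')\,\d z'\ :\ G\subset\R^d,\ \int_G\nu_l\leq T\right\}.$$
By the triangle inequality for $N$, the integrand is non-decreasing in $\rho$. Thus $\Gamma$ is non-decreasing, and $0\leq\Gamma\leq10\eta T$. So its lower right derivative exceeds $\gamma^{13}T$ only on a set of length at most $10\gamma^2$.

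\smallskip

We remove the pair $(x,z)$, where $x=z-\rho\theta$, if this happens at $\rho$ for some $l$ and for the value $T\in2^\Z\cap[T_j(x),2T_j(x))$. There are at most $1/\gamma$ indices $l$. On an interval of values of $\rho$ of length $1/A$, only boundedly many values of $T$ occur, and the polar weight $\rho^{d-1}W(\rho\theta)$ changes by a bounded factor. Hence the removed pairs satisfy \eqref{small}.

\smallskip

To prove (ii), take $z=x+y_0$ and write $y_0=\rho\theta$. The function $\psi$ is non-increasing, so the supremum defining $\Gamma(\rho)$ is attained by the largest set of the form $x+s'K$ (possibly $\R^d$) whose $\nu_l$-mass is at most $T$. This set contains $x+sK$. We use it as a competitor at slightly larger values of $\rho$. As $|N(y)-\rho|\leq4\eta$ on $S_j$, Fatou's lemma gives
$$\int_{S_j\cap sK}\big(1-q(y)\cdot\theta\big)\,\nu_l(x+y)\,\d y\leq\gamma^{13}T.$$
By \eqref{gap}, $|q(y)-c|\leq\gamma^6+3d\gamma^{-7}(1-q(y)\cdot\theta)$. Since $\gamma^6T_j=\gamma\beta$, we obtain (ii).

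\smallskip

\noindent{\it Step 4}. For each $w\in\mathcal W$ we remove the pairs $(x,z)$ such that $q(z-x)\cdot w>\frac15$ and $|N(z-x)-r|\leq2\eta$ for some $j$-heavy pair $(x,r)$. Fix $z$ and $w$. Suppose that $x$ and $x'=x-\lambda w$ are both removed, with $\lambda\geq\gamma^2$ and $|x-x'|\leq1/A$. By convexity $N(z-x')\geq N(z-x)+\lambda/5$, so Lemma \ref{heavy} forces $\lambda\lesssim A\gamma^2$. On each segment of length $1/A$ parallel to $w$, the removed points therefore form a set of diameter $\lessapprox\gamma^2$. This gives \eqref{small}.

\smallskip

In the situation of (iii) we now have $c\cdot w\leq\frac15$ for all $w\in\mathcal W$. Writing $c=-\mu e+c'$ with $c'\perp e$, this implies $|c'|\leq\mu+\frac15$. Since $|c|\geq1$, it follows that $\mu\geq\frac25$. Hence $|c'|\leq\frac32\mu$ and $|c|\leq2\mu$, that is, $\Psi(-c)=0$.
\end{proof}

For $i<J$ and $j\leq J$ define the error terms
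$$R_i(x)=\int\big(\chi_{\mathcal E_i}(x,x+y)+\osc_iq(y)+\gamma_i\big)\,W(y)\,b_i(x+y)\,\d y,\qquad E_j=\sum_{i<j}R_i.$$
Lemma \ref{exceptional} shows that
\begin{equation}\label{errors}
\int R_i\lessapprox\gamma_i\int b_i.
\end{equation}
Concentration of the normals will be used through the following estimate.

\begin{lemma}\label{shell}
Let $h=H(N)$, where $H$ has bounded variation and vanishes outside $[r-\eta_j,r+\eta_j]$. Suppose that $0\leq h\leq\omega\leq1$, where $\omega$ is a non-increasing function of $N$. If $|c|\leq\kappa$, then
$$|rP(h)-cD(h)|\lessapprox\eta_j\int\omega\,\nu_j+\int h\,|q-c|\,\nu_j+p_j'(h)+E_j.$$
\end{lemma}

\begin{proof}
Let $G(s)=\int_s^\infty H$. For $\theta\in\R^d$, the vector field with components
$$\sum_l\partial_l\big[G(N)(\theta_iy_l-\theta_ly_i)\big]=(d-1)\,G(N)\,\theta_i-h\,\big(N\theta_i-(q\cdot\theta)\,y_i\big)$$
is divergence free, by antisymmetry. Pairing it with $\nabla f(x+\cdot)$ and varying $\theta$, we find
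\begin{equation}\label{identity}
rP(h)-cD(h)=P\big(h\,(r-N)\big)+(d-1)P\big(G(N)\big)+\int h\,(q-c)\,\big(y\cdot\nabla f(x+y)\big)\,\d y.
\end{equation}
We apply \eqref{upper} to each term, coordinate by coordinate. Both $|h\,(r-N)|$ and $G(N)$ are at most $2\eta_j\omega$. For each of the test functions involved, $\osc_i$ is $\lessapprox\osc_ih+(\osc_iq+L_{i+1})W$. The lemma follows.
\end{proof}

\subsection{Conclusion of the proof} Let $x\in U$ be a point at which $v$ is differentiable, and let $r$ be an optimal radius. Then $\nabla v(x)=\nabla_xu(x,r)=r^{-d}P(\chi_{rK})$. We prove that, at the point $x$,
\begin{equation}\label{pointwise}
\Psi(\nabla v)\leq C\beta_J+A^C\Big(\beta+\sum_{j\leq J}E_j\Big).
\end{equation}
By \eqref{errors}, the integral of the right-hand side is at most
$$C\int b_J+A^C\sum_{j\leq J}(J-j+1)\,\gamma_j\int b_j.$$
Since $\gamma_j\leq4^{j-J}\gamma_J$, the estimate \eqref{goal2} will follow.

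\subsubsection*{Step 1: Softening the edge of the body} Call a level $j<J$ {\it active} if there is $y_0\in S_j$ with $(x,x+y_0)\notin\mathcal E_j$. In this case fix such a point and let $c_j=q(y_0)$.

\smallskip

Take $j_0<J$, which will tend to $-\infty$, and start from $\omega_{j_0}=\chi_{rK}$. For $j=j_0+1,\ldots,J-1$ in turn, we {\it stop} and set $j_*=j$ if
\begin{equation}\label{stop}
\int\omega_{j-1}\,\nu_l>t_j\quad\text{for some }l\in[j,J].
\end{equation}
Otherwise we let $\omega_j=\omega_j^-$ if $j$ is active, and $\omega_j=\omega_{j-1}$ if it is not. If we never stop, we set $j_*=J$. From now on, only the active levels in $(j_0,j_*)$ are considered.

\smallskip

If a level $i$ is not active, then $\int_{S_i}b_i\lesssim R_i$. The functions $\osc_i\chi_{rK}$ and $\osc_i\omega_n^\pm$, for $n<i$, are supported in $S_i$. Together with \eqref{lipschitz}, this gives for $j\leq j_*$
\begin{equation}\label{prices}
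\begin{aligned}
p_j'(\omega_n^\pm)&\lessapprox E_j&&\text{if $n\leq j$ is active and no level in $(n,j)$ is active},\\
p_j'(\chi_{rK})&\lessapprox E_j+o(1)&&\text{if no level in $(j_0,j)$ is active}.
\end{aligned}
\end{equation}
Here $o(1)$ accounts for the levels $i\leq j_0$. It tends to $0$ as $j_0\to-\infty$, because the $b_i$ are uniformly bounded.

\subsubsection*{Step 2: Consecutive normals are close} We claim that, for each active $j$,
\begin{equation}\label{Q}
Q_j:=\max_{j\leq l\leq J}\int_{S_j}\omega_{j-1}\,|q-c_j|\,\nu_l\lessapprox\gamma_j\beta.
\end{equation}
At the first active level $\omega_{j-1}=\chi_{rK}$ and $F_l(r)\leq t_j$, so this is Lemma \ref{exceptional} (ii).

\smallskip

Now let $n<j$ be consecutive active levels, so that $\omega_{j-1}=\omega_n^-$. Fix $l\in[j,J]$ and put $\mu_l=\min\{t_j,\int_{S_n}\nu_l\}$. We did not stop at $j$, so $F_l(r-2\eta_n)\leq t_j$. By continuity there is $s$ such that $\int_{S_n\cap sK}\nu_l=\mu_l$ and $F_l(s)\leq2t_j\leq T_j\leq T_n$. On $S_n\cap sK$ we may then apply Lemma \ref{exceptional} (ii) at both levels, which gives
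\begin{equation}\label{overlap}
|c_j-c_n|\,\mu_l\lessapprox\gamma_j\beta.
\end{equation}
Since $\omega_n^-\leq\omega_{n-1}$ and $\int_{S_n}\omega_n^-\nu_l\leq\mu_l$, we have
$$\int_{S_j}\omega_n^-\,|q-c_j|\,\nu_l\leq\int_{S_j\cap(r-2\eta_n)K}|q-c_j|\,\nu_l+Q_n+|c_j-c_n|\,\mu_l.$$
Hence $Q_j\leq Q_n+A^C\gamma_j\beta$, and \eqref{Q} follows by summing a geometric series.

\smallskip

By \eqref{signs}, $0\leq D(\omega_n^-)\leq D(\omega_n^--\omega_n^+)$. We apply \eqref{upper} at the level $j$ to both of these quantities, and use \eqref{prices}. This gives $D(\omega_n^-)\lessapprox\mu_j+E_j$. From \eqref{overlap} and $|c_j-c_n|\leq2\kappa$ we then get
\begin{equation}\label{change}
|c_j-c_n|\,D(\omega_n^-)\lessapprox\gamma_j\beta+E_j.
\end{equation}

\subsubsection*{Step 3: An almost invariant vector} For active $j$ let $V_j=rP(\omega_j^-)-c_jD(\omega_j^-)$. If $n<j$ are consecutive active levels and $h=\omega_{j-1}-\omega_j$, then
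$$V_n-V_j=rP(h)-c_jD(h)+(c_j-c_n)D(\omega_n^-).$$
We apply Lemma \ref{shell} with $\omega=\omega_{j-1}$, and use \eqref{prices}, \eqref{Q} and \eqref{change}. The result is
$$|V_n-V_j|\lessapprox\gamma_j\beta+E_j.$$
If there is an active level, then $1<r<b$ and so $D(\chi_{rK})=0$. For the first active level $j$ the same argument therefore gives $|r^{d+1}\nabla v-V_j|\lessapprox\gamma_j\beta+E_j+o(1)$. Adding up, if $n$ is the last active level,
\begin{equation}\label{last}
\big|r^{d+1}\nabla v-V_n\big|\lessapprox\beta+\sum_{j\leq J}E_j+o(1).
\end{equation}

\subsubsection*{Step 4: The last active level} Suppose first that $F_n(r+2\eta_n)>T_n$. Then $(x,r)$ is $n$-heavy, so $\Psi(-c_n)=0$ by Lemma \ref{exceptional} (iii). By \eqref{signs} and sublinearity, $\Psi(V_n)\leq r\Psi(P(\omega))$ with $\omega=\omega_n^-$.

\smallskip

Suppose instead that $F_n(r+2\eta_n)\leq T_n$, and let $h=\omega_n^+-\omega_n^-$. Lemma \ref{exceptional} (ii) now applies to the whole shell, and Lemma \ref{shell} gives $|rP(h)-c_nD(h)|\lessapprox\gamma_n\beta+E_n$. By \eqref{signs} there is $\tau\in[0,1]$ with $\tau D(h)=-D(\omega_n^-)$. With $\omega=\omega_n^-+\tau h$ we get $|V_n-rP(\omega)|\lessapprox\gamma_n\beta+E_n$.

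\smallskip

If there is no active level, we take $\omega=\chi_{rK}$. In all three cases $\omega_{j_*-1}\leq\omega\leq1$, and by \eqref{prices} and \eqref{last},
$$p_{j_*}'(\omega)\lessapprox E_{j_*}+o(1),\qquad\Psi(\nabla v)\leq\Psi(P(\omega))+A^C\Big(\beta+\sum_{j\leq J}E_j\Big)+o(1).$$

It remains to bound $\Psi(P(\omega))$. If we never stopped, then \eqref{lower} gives
$$\Psi(P(\omega))\leq2p_J(\omega)\leq C\beta_J+A^CE_J+o(1).$$
If we stopped, take $l$ as in \eqref{stop}, with $j=j_*$. Then
$$p_l(\omega)\leq p'_{j_*}(\omega)+C\sum_{i=j_*}^J\beta_i\leq p_{j_*}'(\omega)+C\gamma_{j_*}t_{j_*}.$$
Since $\Psi(p)=(\Phi(p)-e\cdot p)_+$, the two inequalities in \eqref{lower} give
$$\Psi(P(\omega))\leq\big(3p_l(\omega)-t_{j_*}\big)_+\leq3p_{j_*}'(\omega)\lessapprox E_{j_*}+o(1).$$
Letting $j_0\to-\infty$ we obtain \eqref{pointwise}. This completes the proofs of Proposition \ref{block} and Theorem \ref{Thm1}.

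\section{Proofs of Theorems \ref{Thm2} and \ref{Thm3}}

\subsection{Proof of Theorem \ref{Thm2}} The upper bounds follow from Theorem \ref{Thm1}. For the lower bounds write $x=(x_1,x')\in\R\times\R^{d-1}$, let $B'$ be the unit ball of $\R^{d-1}$, and take
$$K=(-1,1)\times\tfrac\kappa2B',\qquad f=\chi_{(-1/d,\,1/d)\times B'}.$$
Then $\kappa(K)\leq\kappa$ and $\Var(f)\leq4|B'|$. Let $\rho=\kappa r/2$, and assume that $\rho\leq\kappa/(4d)$. If $|x_1|<1/(2d)$ and $|x'|\leq\rho-1$, then the average of $f$ over $x+rK$ equals $\rho^{1-d}$. Both maximal functions tend to $0$ as $|x_1|\to\infty$. Choosing $\rho=|x'|+1$ and integrating the variation along the lines parallel to the first axis, we get
$$\Var(M_Kf)\geq(d-1)|B'|\int_d^{\kappa/(8d)}\frac{s^{d-2}}{(s+1)^{d-1}}\,\d s\gtrsim d\,|B'|\log\frac{\kappa}{8d^2}\gtrsim d\log\kappa\,\Var(f).$$
The last step uses $\kappa\geq8d^3$ and $d\geq2$.

\smallskip

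For $M_K^{\rm dy}$, there are $\gtrsim\log\kappa$ dyadic radii with $d\leq\rho\leq\kappa/(4d)$. The corresponding annuli $\{\rho/2-1<|x'|\leq\rho-1\}$ are disjoint. Each contributes at least $\frac12(1-1/\rho)^{d-1}|B'|\gtrsim|B'|$ to the variation, which proves the second lower bound.

\subsection{Proof of Theorem \ref{Thm3}} Since $f\in L^1(\R^d)$ is nonzero, $\epsilon:=\Var_\theta(f)/\Var(f)$ lies in $(0,1]$. Let $T$ be the linear map that fixes $\theta$ and multiplies $\theta^\perp$ by $\epsilon$. Then
$$M_{T^{-1}K}(f\circ T)=(M_Kf)\circ T,\qquad\kappa(T^{-1}K)\leq\kappa/\epsilon,\qquad\Var(f\circ T)=\frac{|T\,Df|(\R^d)}{\det T}.$$
Applying Theorem \ref{Thm1} to $T^{-1}K$ and $f\circ T$, we get
$$\Var_\theta(M_Kf)\leq|T\,DM_Kf|(\R^d)\lesssim d\log(2d\kappa/\epsilon)\,\big(\Var_\theta(f)+\epsilon\Var(f)\big),$$
which is the desired bound.

\smallskip

\noindent{\it Remark}: In the proof of Theorem \ref{Thm2} only the derivative in $x_1$ was used. After a dilation in $x'$, the example takes place on the fixed cylinder $(-1,1)\times B'$. With $\theta$ the first coordinate vector, it then satisfies $\Var(f)/\Var_\theta(f)\simeq\kappa$ and $\Var_\theta(M_Kf)\gtrsim d\log\kappa\,\Var_\theta(f)$. Thus the factor $d$ and the logarithm in Theorem \ref{Thm3} are both needed.

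\end{document}
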